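\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\DIV}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\title[Norm inflation for the Gravity-Capillary equations]{Norm inflation above the scaling exponent for the periodic Gravity-Capillary equations}
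\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the periodic irrotational gravity capillary system is ill-posed in Sobolev spaces strictly smoother than the scale invariant one. The phase space is $H^{s+\frac12}(\T^d)\times H^s(\T^d)$ and the scaling exponent is $\frac{d+1}2$. For $1<s<\frac54$ when $d=1$, and for $\frac12<s<2$ when $d=2$, we construct smooth solutions that are arbitrarily small initially and arbitrarily large after an arbitrarily short time. When $d=2$ a fixed fraction of the energy crosses any prescribed number of octaves.

In the first part we study finite dimensional models in which a wave climbs a long chain of resonances. For $d=1$ the nonlinear frequency shifts obstruct this transfer. We overcome them with auxiliary long waves, which sweep the chain through its resonances one after another. In the second part we show that water waves follow these models, by means of energy estimates that are uniform in the period.

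\medskip
\noindent\textbf{\textit{Keywords---}} Flow map, Ill-posedness, Gravity-Capillary equations, Energy cascade, Autoresonance.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The flow map of the gravity capillary water waves system is continuous on sufficiently smooth Sobolev spaces, and it is known to be little better than that. Chen, Marzuola, Spirn and Wright \cite{CMSW} showed that it fails to be $C^3$ at low regularity. Said \cite{Said1} showed that it is not uniformly continuous, and that a Lipschitz estimate must lose at least half a derivative. In \cite{Said2} he studied Lipschitz estimates with loss, for dispersive Burgers equations and for a renormalization of the periodic water waves flow.

One should separate two kinds of negative statement about a Cauchy problem.
\begin{itemize}
\item The flow map is irregular. This rules out a proof by contraction, but the problem may still be well-posed. The results above are of this kind.
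\item There is \emph{norm inflation}: smooth data tending to $0$ produce solutions that become unbounded in times tending to $0$. Then the flow map has no continuous extension to the space, and no a priori estimate holds in it.
\end{itemize}
The introduction of \cite{Said2} lists three questions: blow up, the least regularity at which the problem is well-posed, and the regularity of the flow map. It proposes the third as a way to approach the first two. A negative answer to the second question requires a statement such as norm inflation. For water waves the natural guess is that the obstruction lies at the scaling exponent. We show that this guess is false for periodic waves with surface tension, in both physical dimensions.

\subsection{The periodic gravity capillary equation}
\subsubsection{The equations}
Let $d\in\{1,2\}$ and $\T^d=(\R/2\pi\Z)^d$. The fluid is infinitely deep and lies below the graph of $\eta(t,\cdot)$. We write $\psi$ for the trace of the velocity potential and $G(\eta)$ for the Dirichlet-Neumann operator. We normalize the surface tension to $1$ and fix any gravity $g\ge0$. The equations are \cite{Zak,CS}
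\begin{equation}\label{WW}
\begin{cases}
\partial_t\eta=G(\eta)\psi,\\[1mm]
\partial_t\psi=-g\eta+\DIV\dfrac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\dfrac{|\nabla\psi|^2}2+\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.
\end{cases}
\end{equation}
They are the Hamilton equations of
\begin{equation}\label{Ham}
H=\Big\langle \tfrac12\psi\, G(\eta)\psi+\tfrac g2\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big\rangle,
\end{equation}
where $\av{\cdot}$ denotes the average in $x$. We take $\eta$ with mean zero, and we identify $\psi$, which matters only up to a function of time, with its mean zero part. We put $U=(\eta,\psi)$ and $\cH^s=H^{s+\frac12}_0(\T^d)\times H^s_0(\T^d)$. The energy corresponds to $s=\frac12$. For $g=0$ the system has the symmetry $(\eta,\psi)\mapsto(N^{-1}\eta,N^{-\frac12}\psi)(N^{\frac32}t,Nx)$, whose critical exponent is
\[
s_c=\tfrac{d+1}2.
\]

\subsubsection{Known results}
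Alazard, Burq and Zuily \cite{ABZ} proved local well-posedness for $s>2+\frac d2$. Dispersive estimates have since lowered this exponent \cite{PN2,Ng,Ai}, but it remains well above $s_c$.

For small and very smooth periodic data the Sobolev norms are known to be stable for long times. When $d=1$, data of size $\eps$ stay small for a time $\eps^{-2}$ \cite{IT,BFF}, and for any power of $\eps^{-1}$ if the parameters avoid a null set \cite{BD,BMM}. When $d=2$ and the parameters avoid a null set, Ionescu and Pusateri \cite{IP} reached the time $\eps^{-\frac53+}$, and Feola, Montalto and Murgante \cite{FMM} the time $\eps^{-2}$.

In the other direction, weak turbulence theory predicts that capillary waves carry energy to small scales \cite{ZF}. The rigorous results on the creation of small scales that we know of, such as \cite{LMMT,Tu}, concern flows with vorticity.

\subsubsection{Norm inflation}
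Set
\[
s_d=s_c+\tfrac d4,\qquad\text{that is}\qquad s_1=\tfrac54,\quad s_2=2 .
\]
By a smooth solution on $[0,T]$ we mean one of class $C^\infty([0,T]\times\T^d)$.

\begin{theorem}\label{thm1}
Suppose that $d=1$ and $1<s<\frac54$, or that $d=2$ and $\frac12<s<2$. For every $\delta>0$ there are $T\in\,]0,\delta[$ and a smooth solution of \eqref{WW} on $[0,T]$ such that
\[
\norm{U(0)}_{\cH^s}\le\delta,\qquad \norm{U(T)}_{\cH^s}\ge\delta^{-1},\qquad \sup_{[0,T]\times\T^d}|\nabla\eta|\le\delta .
\]
In particular \eqref{WW} is ill-posed in $\cH^s$ for every $s\in\,]s_c,s_d[$.
\end{theorem}

The same construction limits the norms that can control the propagation of regularity.

\begin{theorem}\label{thm2}
Let $d\in\{1,2\}$, $\frac12<r<s_d$ and $\sigma>1$. For every $\delta>0$ there are $T\in\,]0,\delta[$ and a nonzero smooth solution of \eqref{WW} on $[0,T]$ such that
\[
\sup_{[0,T]}\big(\norm{\eta}_{C^{r+\frac12}}+\norm{\psi}_{C^r}\big)\le\delta,\qquad \norm{U(T)}_{\cH^\sigma}\ge\delta^{-1}\norm{U(0)}_{\cH^\sigma}.
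\]
\end{theorem}

For two dimensional interfaces the growth comes from a cascade of the energy itself. Let $e_n=(g+|n|^2)|\hat\eta(n)|^2+|n||\hat\psi(n)|^2$ be the linear energy in the mode $n$.

\begin{theorem}\label{thm3}
Let $d=2$. There is $c_*>0$ with the following property. For all $\Lambda>1$ and $\delta>0$ there are $N_0\ge1$, $T\in\,]0,\delta[$ and a nonzero smooth solution of \eqref{WW} on $[0,T]$, with $|\nabla\eta|\le\delta$, such that
\[
\sum_{|n|>N_0}e_n(0)\le\delta\sum_n e_n(0),\qquad \sum_{|n|\ge\Lambda N_0}e_n(T)\ge c_*\sum_n e_n(0).
\]
\end{theorem}

We make a few comments.
\begin{enumerate}
\item To our knowledge Theorem \ref{thm1} is the first norm inflation result for irrotational water waves above scaling. No value of $g$ is excluded.
\item A wave train of frequency $N$ and unit size in $\cH^s$ has slope $\eps=N^{\frac12-s}$. The first resonances involve three waves if $d=2$ and four if $d=1$, so they act in a time $N^{-\frac32}\eps^{d-3}$. This time is short exactly when $s<s_d$. For $s>s_c$ it exceeds the time $N^{-\frac12}$ in which the wave goes around the torus, so the construction relies on periodicity.
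\item On $\R^d$, de Poyferr\'e and Nguyen \cite{PN1} propagate Sobolev regularity under a control of $(\eta,\psi)$ in $C^{\frac52+}\times C^{2+}$. By Theorem \ref{thm2}, an a priori estimate of this type on $\T^2$ cannot hold with exponents below $\frac52$ and $2$.
\item We do not prove well-posedness for $s>s_d$, and a gap remains between $s_d$ and the positive results. Nor do we prove that a single solution blows up.
\end{enumerate}

\subsection{Strategy of the proof}
Like the work of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} on the Schr\"odinger equation, the proof combines a finite dimensional model with an approximation argument. See \cite{CDS} for the use of resonances to prove ill-posedness.

In our model a wave of frequency $\xi_0$ absorbs waves of frequency about $1$, which we call pumps, and passes through frequencies $\xi_1,\dots,\xi_n$ with $|\xi_n|\approx n^{2/3}$. The pumps have total energy of order $n$, and a fixed part of it ends up at high frequency. For $d=2$ each step is a resonant triad \cite{McG}, and a virial identity shows that the wave does climb.

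For $d=1$ each step is a resonant quartet. The waves then shift each other's frequencies at the same order as they exchange energy, and these shifts detune the resonances. We add a quartet of very long waves, which we call the clock. As its waves slowly exchange energy, they change the detuning of every step at a controlled rate. The chain then follows a moving ground state, which travels from $\xi_0$ to $\xi_n$. This phase locking is known in physics as autoresonance \cite{FF}. The point here is that the sweep is produced by the water waves themselves, and that the clock has negligible $\cH^s$ norm when $s>s_c=1$.

To pass to \eqref{WW} we multiply all frequencies by a large integer $N$. Exact resonances need not exist on the lattice, and near resonances replace them, as in \cite{CNP}. An elementary lemma provides near resonances with relative error $N^{-3/2}$, which is precisely what the range $s<s_d$ requires. A finite dimensional normal form then gives an approximate solution. Its stability follows from the Hamiltonian structure and two time derivatives of the equation. For $d=1$ we also use a cubic correction of the energy in the spirit of \cite{HITW}. No paradifferential calculus is needed, and none of the results on the Cauchy problem quoted above is used.

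Section \ref{sec:model} treats the models and Section \ref{sec:proof} proves the theorems. The stability estimate is proved in Section \ref{sec:energy}. The appendices contain the interaction coefficients and two lemmas on the choice of frequencies.

\section{Study of the model problems}\label{sec:model}

\subsection{Chains of resonances}
Put $\Omega(k)=|k|^{3/2}$ and $\hat k=(k,\Omega(k))$ for $k\in\R^d\setminus\{0\}$. A \emph{step} from $\xi$ to $\xi'$ is a relation
\begin{equation}\label{step}
\hat\xi'=\hat\xi+\hat p+\hat q,\quad \xi,p>0>q\quad(d=1),\qquad\qquad \hat\xi'=\hat\xi+\hat p\quad(d=2).
\end{equation}
The frequencies $p,q$ are its \emph{pumps}, and $m=3-d$ is their number.

The steps issued from $\xi$ contain an analytic curve parametrized by $r=|p|\in\,]0,\infty[$. Indeed, for $d=1$ the function $\Omega(\xi+p+q)-\Omega(\xi)-\Omega(p)-\Omega(q)$ has positive derivative in $q\in\,]-p,0[$ and changes sign. For $d=2$ the lengths $|\xi|$, $r$, $(|\xi|^{3/2}+r^{3/2})^{2/3}$ form a nondegenerate triangle, whose orientation we fix. As $r\to0$,
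\begin{equation}\label{smallr}
0<p+q=O(r^{\frac32})\quad(d=1),\qquad p=re_2+\tfrac23|\xi|^{-\frac12}r^{\frac32}e_1+O(r^2)\quad(d=2),
\end{equation}
where $(e_1,e_2)$ is orthonormal and $e_1=\xi/|\xi|$. A step is \emph{thin} if $|p|\le2|\xi|/R_0$. Here $R_0>8$ is an absolute constant, taken large enough for the asymptotic formulas below to apply.

\begin{definition}
A \emph{chain} is a sequence $\xi_0,\dots,\xi_n$ with a step from $\xi_{j-1}$ to $\xi_j$ for each $j\ge1$, with pumps $p_j$ (and $q_j$). A \emph{configuration} $\cV$ is the set of all frequencies, pumps included, of one or two chains. Its \emph{generators} are the pumps and the first frequency of each chain. It is \emph{generic} if:
\begin{enumerate}
\item[(G1)] the generators are linearly independent over $\Z$;
\item[(G2)] whenever $k\ne0$ and $\hat k$ is an integer combination of the $\hat v$, $v\in\cV$, one has $k\in\cV$.
\end{enumerate}
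\end{definition}

A single frequency is a generic configuration. The next lemma, proved in Appendix \ref{app:freq}, shows that every configuration we use can be made generic by an arbitrarily small perturbation.

\begin{lemma}\label{lem:generic}
A generic configuration stays generic when one of its chains is extended by a step, for all but countably many values of $r$. For $d=1$ it also stays generic when a new chain is started at $\zeta>0$, for all but countably many $\zeta$.
\end{lemma}

Let $\cV$ be generic. To $A\in\C^{\cV}$ we attach the linear capillary wave $U_1=(\eta,\psi)$,
\[
\eta=\sqrt2\sum_{k\in\cV}|k|^{-\frac14}\RE\big(A_ke^{i(k\cdot x-\Omega(k)t)}\big),\qquad
\psi=\sqrt2\sum_{k\in\cV}|k|^{\frac14}\IM\big(A_ke^{i(k\cdot x-\Omega(k)t)}\big).
\]
We write $I_k=|A_k|^2$ and $E_k=\Omega(k)I_k$ for the action and the energy of a mode. The cubic and quartic terms of \eqref{Ham} are \cite{CS}
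\begin{equation}\label{H34}
\begin{aligned}
H_3&=\tfrac12\big\langle\eta\big(|\nabla\psi|^2-(|D|\psi)^2\big)\big\rangle,\\
H_4&=\tfrac12\big\langle(\eta|D|\psi)\,|D|(\eta|D|\psi)+\eta^2\,\Delta\psi\,|D|\psi\big\rangle-\tfrac18\av{|\nabla\eta|^4}.
\end{aligned}
\end{equation}
With averages taken over $\R^d$, define
\begin{equation}\label{defZ}
Z(A)=H_4(U_1)+\tfrac12DH_3(U_1)U_2\quad(d=1),\qquad Z(A)=H_3(U_1)\quad(d=2).
\end{equation}
Here $U_2=(\eta_2,\psi_2)$ is the bound wave, that is the mean zero solution of
\begin{equation}\label{bound}
\partial_t\eta_2=|D|\psi_2+\partial_\psi H_3(U_1),\qquad\partial_t\psi_2=\partial_x^2\eta_2-\partial_\eta H_3(U_1)
\end{equation}
formed from the products of two exponentials of $U_1$. By (G1), $Z$ does not depend on $t$. It is computed in Appendix \ref{app:coef}.

\begin{lemma}\label{lem:coef}
$(1)$ For $d=2$, $Z=\sum_{\mathrm{steps}}2\kappa\RE(\bar A_{\xi'}A_\xi A_p)$, where $\kappa$ depends continuously on the step. If $|p|=1$ and $|\xi|=R$ is large, then $\kappa=R^{1/2}F(R^{-1/2})$, with $F$ analytic near $0$ and $F(0)>0$.

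$(2)$ For $d=1$, put $c_k=\operatorname{sgn}(k)|k|^{1/2}$. Then
\[
Z=-\frac1{16}\sum_kE_k^2+\sum_{|l|<|k|}\cT\Big(\frac{c_l}{c_k}\Big)E_kE_l-\sum_{\mathrm{steps}}\kappa\RE(\bar A_{\xi'}A_\xi A_pA_q).
\]
The coefficient $\kappa$ is continuous, homogeneous of degree $3$ in the frequencies, and positive on thin steps. The function $\cT$ is smooth on $[-1,1]$, with
\begin{equation}\label{Texp}
\cT(1)=-\tfrac14,\qquad \cT(x)=-\tfrac34+x-\tfrac12x^2+O(x^3).
\end{equation}
\end{lemma}

For each chain put $y_j=\sum_{i\ge j}I_{\xi_i}$, and choose a real \emph{detuning} $\Delta_j$ for each step. The \emph{model} is the system
\begin{equation}\label{model}
i\,\frac{dA_k}{d\tau}=\frac{\partial}{\partial\bar A_k}\Big(Z+\sum_{\mathrm{steps}}\Delta_jy_j\Big).
\end{equation}
For each chain it conserves $y_0$ and all the $I_{p_j}+y_j$ and $I_{q_j}+y_j$, so its solutions are global. We measure them by
\[
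\cN_s(A)^2=\sum_{k\in\cV}|k|^{2s+\frac12}I_k .
\]

\subsection{The model for \texorpdfstring{$d=2$}{d=2}}

\begin{proposition}\label{prop:2}
There is $\theta>0$ such that, for all large $n$, there are a generic configuration with thin steps, a solution of \eqref{model} and a time $T_0$ with the following properties: $A(0)$ is supported in $|k|\le2R_0$, and
\[
\sum_kI_k(0)=2n+1,\qquad\sum_{|k|\ge\theta n^{2/3}}I_k(T_0)\ge\theta .
\]
\end{proposition}

\begin{proof}
Start with a chain with $|\xi_0|=R_0$ and $|p_j|=1$, so that $|\xi_j|^{3/2}=R_0^{3/2}+j$. By Lemma \ref{lem:coef}, the derivative of $\kappa^2$ in $R$ tends to $F(0)^2$ as $R\to\infty$. With the convention $\kappa_0=0$ we get, for large $n$,
\begin{equation}\label{kap}
\kappa_{j+1}^2-\kappa_j^2>c\,n^{-\frac13}\quad(0\le j<n),\qquad\kappa_n^2<Cn^{\frac23}.
\end{equation}
We perturb the chain into a generic one, keeping \eqref{kap} and $|\xi_j|\ge j^{2/3}$.

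Take $\Delta_j=0$ and look for a solution $A_{\xi_j}=x_j$, $A_{p_j}=i\pi_j$ with $x_j,\pi_j$ real. Put $f_j=\kappa_j\pi_j$ and $f_0=f_{n+1}=0$. The system becomes
\[
\dot x_j=f_jx_{j-1}-f_{j+1}x_{j+1},\qquad\dot\pi_j=-\kappa_jx_{j-1}x_j .
\]
We start from $x_0=1$, $x_j=0$ and $\pi_j=\sqrt2$ for $j\ge1$. Then $y_0=1$ and $f_j^2=\kappa_j^2(2-y_j)$ for all times.

Let $V=\sum_jjx_j^2$. We have $\dot V=2\sum_jf_jx_{j-1}x_j$. In the next derivative the terms $f_jf_{j+1}x_{j-1}x_{j+1}$ cancel, and
\[
\tfrac12\ddot V=\sum_{j=0}^n(f_{j+1}^2-f_j^2)x_j^2-\sum_{j=1}^n\kappa_j^2x_{j-1}^2x_j^2 .
\]
For $j<n$ one has $f_{j+1}^2-f_j^2=(\kappa_{j+1}^2-\kappa_j^2)(2-y_j)+\kappa_{j+1}^2x_j^2$. Since $\kappa_j$ increases,
\[
\sum_{j=1}^n\kappa_j^2x_{j-1}^2x_j^2\le\sum_{j<n}\kappa_{j+1}^2x_j^4+\tfrac12\kappa_n^2x_n^4 .
\]
Therefore
\begin{equation}\label{virial}
\tfrac12\ddot V\ge c\,n^{-\frac13}(1-x_n^2)-3\kappa_n^2x_n^2 .
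\end{equation}
On the other hand $\frac d{d\tau}\sum e^jx_j^2\le Cn^{1/3}\sum e^jx_j^2$. Hence $x_n^2\le e^{-n/2}$ up to the time $T_0=c'n^{2/3}$, if $c'$ is small. Then \eqref{virial} gives $V(T_0)\ge2\theta n$ for some $\theta\in\,]0,1[$ independent of $n$. As $V\le\theta n+n\sum_{j\ge\theta n}x_j^2$, the modes with $j\ge\theta n$ carry an action at least $\theta$. They satisfy $|\xi_j|\ge\theta n^{2/3}$.
\end{proof}

\subsection{The model for \texorpdfstring{$d=1$}{d=1}}

\begin{proposition}\label{prop:1}
Let $s>1$. There is $C_s$ such that, for every $n\ge1$, there are a generic configuration with thin steps, detunings, a solution of \eqref{model} and a time $T_0$ with
\[
\cN_s(A(0))^2\le C_sn,\qquad \cN_s(A(T_0))^2\ge\tfrac12n^{\frac{4s+1}3}.
\]
\end{proposition}

Fix a generic chain with $\xi_0=R_0$ and $1<p_j<2$. Then $\xi_n\ge n^{2/3}$. We call it the main chain. The second chain, the clock, will have a single step at frequencies of size $\mu\ll1$. The parameters $L,\alpha,\mu$ below are chosen in this order, after $n$.

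\subsubsection{Reduction of the main chain}
We work on the invariant set
\[
y_0=1,\qquad I_{p_j}=I_{q_j}=2-y_j .
\]
The pumps do not vanish on it. Put $B_j=A_{\xi_j}\prod_{i\le j}e^{-\sqrt{-1}(\arg A_{p_i}+\arg A_{q_i})}$. Then $\sum|B_j|^2=1$, and the one form $\sum I_k\,d\arg A_k$ of the main chain equals $\sum|B_j|^2d\arg B_j$ up to a closed form. So the reduced phase space is $\C\mathbb P^n$, with homogeneous coordinates $B_j$ and its standard symplectic form.

The actions are affine functions of $y=(y_1,\dots,y_n)$. We write $\sigma_{jk}=\partial I_k/\partial y_j$. This equals $1$ for $k=\xi_j$, equals $-1$ for $k\in\{\xi_{j-1},p_j,q_j\}$, and vanishes otherwise. The part of $Z$ that involves only the main chain becomes
\[
W(B)=\mathcal Q(y)-\sum_j\kappa_j(2-y_j)\RE(\bar B_jB_{j-1}),
\]
where $\mathcal Q$ is a polynomial of degree two. By Lemma \ref{lem:coef}, the coefficient of $y_j^2$ in $\mathcal Q$ is
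\[
h_j=\big(-\tfrac2{16}-\cT(1)+o(1)\big)\Omega(\xi_j)^2=\big(\tfrac18+o(1)\big)\Omega(\xi_j)^2,
\]
where $o(1)\to0$ as $R_0\to\infty$, uniformly in $j$. Thus $h_j>0$.

\begin{lemma}\label{lem:ground}
Let $\gamma_1,\dots,\gamma_n>0$. If $L$ is large enough, then for every $b\in[0,(n+1)L]$ the function
\begin{equation}\label{Kb}
K_b=W+\sum_{j=1}^n\gamma_j(jL-b)\,y_j
\end{equation}
attains its minimum on $\C\mathbb P^n$ at a single point $B^*(b)$, and this minimum is nondegenerate. Moreover $y_1\le C/L$ at $B^*(0)$ and $y_n\ge1-C/L$ at $B^*((n+1)L)$, with $C$ independent of $L$.
\end{lemma}

\begin{proof}
Let $\mathbb P_j$ be the projective line on which only $B_{j-1}$ and $B_j$ may be nonzero. On it we use $y=y_j$ and the relative phase $\vartheta$. For any $\Delta\in\R$,
\[
W+\Delta y_j=h_jy^2+(\text{affine function of }y)-\kappa_j\varrho(y)\cos\vartheta,\qquad\varrho(y)=(2-y)\sqrt{y(1-y)} .
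\]
With $a=y(1-y)\le\frac14$ one has $\varrho''\le a^{-3/2}(a-\frac14)\le0$, and $\varrho'$ is infinite at both ends. So this function has a unique minimum on $\mathbb P_j$. It lies at $\vartheta=0$ and $0<y<1$, and it is nondegenerate.

Suppose that the first assertion fails along a sequence $L\to\infty$, $b=b_L$. Write $K_b=W+\sum_i\varepsilon_i|B_i|^2$, where $\varepsilon_i-\varepsilon_{i-1}=\gamma_i(iL-b)$. Choose $j\in\{1,\dots,n\}$ with $jL$ closest to $b$. After extraction, $j$ is fixed and $\varepsilon_j-\varepsilon_{j-1}$ has a limit in $[-\infty,\infty]$. If the limit is finite let $\mathcal I=\{j-1,j\}$. Otherwise let $\mathcal I$ consist of that one of these two indices for which $\varepsilon_i$ is smaller.

Since $iL-b\le-L/2$ for $i<j$ and $iL-b\ge L/2$ for $i>j$, we have, up to a constant,
\[
K_b=W_L+\sum_{i\notin\mathcal I}\varepsilon_i'|B_i|^2,\qquad\varepsilon_i'\to+\infty ,
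\]
where $W_L$ converges in $C^2$. The set $\{B_i=0,\ i\notin\mathcal I\}$ is a point or the line $\mathbb P_j$. On it the limit of $W_L$ has a unique minimum $B^\infty$, which is nondegenerate. All minimizers of $K_b$ converge to $B^\infty$.

Near $B^\infty$, fix the phase by making one nonzero coordinate positive, and use the other $B_i$ as a chart. For large $L$ the Hessian of $K_b$ is positive definite on a fixed ball of this chart, because $\varepsilon_i'\to+\infty$ in the transverse directions. So the minimizer is unique and nondegenerate, a contradiction.

The last assertion follows by comparing $B^*(0)$ with the point $|B_0|=1$, and $B^*((n+1)L)$ with the point $|B_n|=1$.
\end{proof}

For fixed $L$ the conclusions persist under small changes of the $\gamma_j$, with uniform bounds, and $B^*$ is smooth in $b$. We need the following form of the adiabatic theorem.

\begin{lemma}\label{lem:adiab}
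Let $b(\tau)\in[0,(n+1)L]$ satisfy $|\dot b|\le C\rho$ and $|\ddot b|\le C\rho^2$ on $[0,T_0]$, where $T_0\le C/\rho$ and $\rho\le1$. The trajectory of the Hamiltonian $K_{b(\tau)}$ issued from $B^*(b(0))$ stays within $O(\rho)$ of $B^*(b(\tau))$.
\end{lemma}

\begin{proof}
Conjugate by a smooth family of unitary matrices that sends $B^*(b)$ to a fixed point $o$. The Hamiltonian becomes $\tilde K_b+\dot b\,G_b$ with $G_b$ smooth, and we may assume $\tilde K_b(o)=G_b(o)=0$. If $\ell$ is the distance to $o$, then
\[
\tilde K_b\approx\ell^2,\qquad|\partial_b\tilde K_b|\le C\ell^2,\qquad|G_b|+|\partial_bG_b|\le C\ell .
\]
For $C_1$ large, $\mathcal E=\tilde K_b+\dot bG_b+C_1\rho^2$ is comparable to $\ell^2+\rho^2$. Along the trajectory,
\[
\dot{\mathcal E}=\dot b\,\partial_b\tilde K_b+\ddot b\,G_b+\dot b^2\partial_bG_b=O(\rho\,\mathcal E).
\]
The Gronwall lemma concludes the proof.
\end{proof}

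\subsubsection{The clock}
Fix a step $\cS^0$ with $|p|<\xi/R_0$. For each small $\mu$ choose a step $\cS^\mu$, tending to $\cS^0$ as $\mu\to0$, such that the main chain and the rescaled step $\mu\cS^\mu$ form a generic configuration. We give this step the detuning $0$. Let $y_*$ be the action of its highest frequency, and let $\sigma_{*l}=\pm1$ be its signs. Then $I_l(\tau)=I_l(0)+\sigma_{*l}(y_*(\tau)-y_*(0))$ for each frequency $l$ of the clock.

The two chains interact only through the terms $T_{kl}I_kI_l$ of $Z$, with $k$ in the main chain and $l$ in the clock. By \eqref{Texp},
\begin{equation}\label{Tkl}
T_{kl}=-\tfrac34\Omega(k)\Omega(l)+k\,l|l|-\tfrac12|k|^{\frac12}|l|^{\frac52}+O(\mu^3).
\end{equation}
By \eqref{step}, the first two terms vanish when summed against $\sigma_{jk}$. The function $x^{1/3}$ is strictly subadditive and $x^{5/3}$ is strictly superadditive, so \eqref{step} also gives $\sum_k\sigma_{jk}|k|^{1/2}<0$ and $\sum_l\sigma_{*l}|l|^{5/2}>0$. Consequently
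\[
\sum_{k,l}\sigma_{jk}T_{kl}\sigma_{*l}=\mu^{\frac52}\gamma_j^\mu,\qquad\text{where }\gamma_j^\mu\to\gamma_j>0\text{ as }\mu\to0.
\]
Once the initial state of the clock is given, we choose
\[
\Delta_j=\gamma_j^\mu jL-\sum_{k,l}\sigma_{jk}T_{kl}I_l(0).
\]
The reduced main chain then evolves exactly by the Hamiltonian \eqref{Kb}, with coefficients $\gamma_j^\mu$ and with
\[
b(\tau)=\mu^{\frac52}\big(y_*(0)-y_*(\tau)\big).
\]

\subsubsection{Proof of Proposition \ref{prop:1}}
Choose $L$ so large that Lemma \ref{lem:ground} applies with $C/L\le\frac14\xi_n^{-2s-\frac12}$. Write the amplitudes of the clock as $A_l=(\alpha\mu^{-5/2})^{1/2}\tilde A_l$, and put $\rho=\alpha\mu^{1/2}$. By homogeneity and \eqref{Tkl},
\begin{equation}\label{clock}
i\,\frac{d\tilde A_l}{d\tau}=\rho\,\frac{\partial Z^\mu}{\partial\bar A_l}(\tilde A)+r_l(\tau)\tilde A_l .
\end{equation}
Here $Z^\mu$ is the Hamiltonian of the single step $\cS^\mu$. The function $r_l=\sum_kT_{kl}I_k$ is real, and it is $O(\mu^{3/2})=o(\rho)$ whatever the state of the main chain. Also $b=\alpha(\tilde y_*(0)-\tilde y_*)$, where $\tilde y_*$ is the rescaled action.

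The coupling of $\cS^0$ is nonzero. We can therefore fix $\tilde A(0)$ so that $\tilde y_*$ has negative derivative under the flow of $Z^0$ on some time interval $[0,t_1]$. Let $2\delta_1$ be its total decrease there, and take $\alpha=(n+1)L/\delta_1$.

In the time variable $\rho\tau$, the solution of \eqref{clock} converges in $C^1$ to this trajectory as $\mu\to0$. So for small $\mu$ the function $b$ increases from $0$ to $(n+1)L$ in a time $T_0\le t_1/\rho$. Since $r_l$ is real, $\dot b$ is $\rho$ times a polynomial in $\tilde A$ and its conjugate. Hence $\dot b=O(\rho)$ and $\ddot b=O(\rho^2)$.

We start the main chain at $B^*(0)$. By Lemmas \ref{lem:ground} and \ref{lem:adiab}, $y_n(T_0)\ge\frac12$ if $\mu$ is small. Thus
\[
\cN_s(A(T_0))^2\ge\tfrac12\xi_n^{2s+\frac12}\ge\tfrac12n^{\frac{4s+1}3}.
\]
At the initial time,
\[
\cN_s(A(0))^2\le R_0^{2s+\frac12}+C_sn+y_1(0)\,\xi_n^{2s+\frac12}+C_s\alpha\mu^{2s-2}.
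\]
The third term is at most $\frac14$. The last one tends to $0$ with $\mu$, because $s>1$.\qed

\section{Norm inflation for the periodic gravity capillary equation}\label{sec:proof}

\subsection{Rescaling and prerequisites}
Let $N$ be a large integer and write
\[
\eta(t,x)=N^{-1}\tilde\eta(N^{\frac32}t,Nx),\qquad\psi(t,x)=N^{-\frac12}\tilde\psi(N^{\frac32}t,Nx).
\]
Then $(\tilde\eta,\tilde\psi)$ solves \eqref{WW} with gravity $g_N=gN^{-2}$, and its frequencies lie in $\Gamma_N=N^{-1}\Z^d\setminus\{0\}$. Put
\[
\omega(\xi)=(|\xi|^3+g_N|\xi|)^{\frac12},\qquad\lambda(\xi)=(|\xi|/\omega(\xi))^{\frac12}.
\]
On $\Gamma_N$ one has $\omega\approx|\xi|^{3/2}$ and $\lambda\approx|\xi|^{-1/4}$, uniformly in $N$. Define $u=(u_1,u_2)$ by $\tilde\eta=\lambda(D)u_1$ and $\tilde\psi=\lambda(D)^{-1}u_2$. The system reads
\begin{equation}\label{eq:u}
\partial_tu=J\nabla H(u),\qquad J(u_1,u_2)=(u_2,-u_1).
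\end{equation}
Let $z_\xi$ be the Fourier coefficients of $z=(u_1+iu_2)/\sqrt2$. Then \eqref{eq:u} says that $i\dot z_\xi=\partial H/\partial\bar z_\xi$, and the quadratic part of $H$ is $H_2=\sum\omega(\xi)|z_\xi|^2$. We use the norms
\[
\norm u_\sigma^2=\sum_{\Gamma_N}(1+|\xi|)^{2\sigma}|\hat u(\xi)|^2,\qquad|u|_\sigma=\sum_{\Gamma_N}(1+|\xi|)^\sigma|\hat u(\xi)| .
\]
The original unknowns satisfy, for $0\le r\le2$ and uniformly in $N$,
\begin{equation}\label{norms}
\begin{gathered}
\norm U_{\cH^s}^2\approx N^{2s-1}\sum|\xi|^{2s+\frac12}|z_\xi|^2,\qquad e_{N\xi}=\omega(\xi)\big(|z_\xi|^2+|z_{-\xi}|^2\big),\\
\norm\eta_{C^{r+\frac12}}+\norm\psi_{C^r}\le CN^{r-\frac12}|u|_{\frac94},\qquad\norm{\nabla\eta}_{L^\infty}\le C|u|_{\frac34}.
\end{gathered}
\end{equation}
The amplitude $\eps$ and the nonlinear rate $\nu$ will be
\begin{equation}\label{eps}
\eps=\eps_0N^{-\beta},\qquad\nu=\eps^m,\qquad\text{with fixed }\eps_0>0\text{ and }0<m\beta<\tfrac32 .
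\end{equation}

We need two results. They are proved in Appendix \ref{app:freq} and Section \ref{sec:energy} respectively.

\begin{lemma}\label{lem:lattice}
Let $\cV$ be a generic configuration with thin steps, and let detunings be given. There are frequencies $k^N\in\Gamma_N$, $k\in\cV$, with $k^N\to k$, such that for every step, with detuning $\Delta$,
\[
\xi'^N=\xi^N+\sum_{\mathrm{pumps}}p^N,\qquad\omega(\xi'^N)-\omega(\xi^N)-\sum_{\mathrm{pumps}}\omega(p^N)=\nu(\Delta+o(1)).
\]
\end{lemma}

\begin{proposition}\label{prop:stab}
There is an integer $M=M(\beta)\ge4$ with the following property. Fix $C_0$ and $T_0$. For each $N$ let $v$ be $C^1$ on $[0,T_0/\nu]$, with spectrum in $\{\xi\in\Gamma_N:C_0^{-1}\le|\xi|\le C_0\}$, and suppose that
\[
|v|_0\le C_0\eps,\qquad|\partial_tv-J\nabla H(v)|_{\frac34}\le C_0\eps^M .
\]
Then for large $N$ there is a smooth solution of \eqref{eq:u} on $[0,T_0/\nu]$ with $u(0)=v(0)$ and $|u-v|_{\frac94}\le\eps^2$.
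\end{proposition}

\subsection{From the model to the equation}

\begin{proposition}\label{prop:real}
Let $A$ solve \eqref{model} on $[0,T_0]$, for a generic configuration with thin steps. For large $N$ there are a smooth solution of \eqref{eq:u} on $[0,T_0/\nu]$ and real numbers $\tilde\omega_k$ such that, uniformly on this interval,
\[
\Big|z(t)-\eps\sum_{k\in\cV}A_k(\nu t)\,e^{i(k^N\cdot x-\tilde\omega_kt)}\Big|_{\frac94}=o(\eps)\qquad\text{as }N\to\infty .
\]
The spectrum of $u(0)$ lies in an annulus independent of $N$.
\end{proposition}

\begin{proof}
Let $\cS$ be the set of nonzero sums of at most $M$ elements of $\pm\cV$. By (G1), the map $k\mapsto k^N$ extends to a homomorphism on the group generated by $\cV$. It is injective on any given finite set once $N$ is large. We use it to identify $\cS$ with a subset of $\Gamma_N$, which lies in a fixed annulus.

Restrict $H$ to the modes $z_k$, $k\in\cS$, and take its Taylor polynomial $H^\cS$ of degree $M+1$. Its coefficients are bounded in $N$ by Lemma \ref{lem:kernel}. For large $N$, each of its monomials $\prod z_{k_i}\prod\bar z_{l_j}$ satisfies $\sum k_i=\sum l_j$. Call such a monomial resonant if also $\sum\Omega(k_i)=\sum\Omega(l_j)$. For the other monomials, the divisors $\sum\omega(k_i^N)-\sum\omega(l_j^N)$ are bounded away from zero.

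The finite dimensional Birkhoff procedure therefore gives a symplectic map $\Phi$, analytic on a fixed ball with uniform bounds, such that
\[
H^\cS\circ\Phi(a)=H_2(a)+Z^N(a)+O(|a|^{M+2}),\qquad\Phi(a)=a+O(|a|^2).
\]
Here $Z^N$ is a sum of resonant monomials of degree at least $3$. The procedure preserves the momentum condition. Thus for $a\in\C^{\cV}$, the terms of degree $j\le M$ in $\Phi(a)$ have frequencies that are sums of $j$ elements of $\pm\cV$.

By (G2), no resonant monomial has exactly one factor with frequency outside $\cV$. So $\C^{\cV}$ is invariant under the flow of $H_2+Z^N$. By (G1), all monomials with frequencies in $\cV$ and zero momentum are resonant.

For $d=2$ the cubic part of $Z^N$ on $\C^{\cV}$ is therefore $H_3$. For $d=1$ no cubic monomial is resonant, since $\Omega$ is strictly superadditive on $]0,\infty[$. The quadratic part $\Phi_2$ of $\Phi$ is then the bound wave, and the quartic part of $Z^N$ on $\C^{\cV}$ is $H_4+\frac12DH_3\,\Phi_2$. In both cases, by \eqref{H34}, the lowest order part of $Z^N$ on $\C^{\cV}$ converges to the function $Z$ of \eqref{defZ}.

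Set $\tilde\omega_k=\omega(k^N)$ on the generators and extend $\tilde\omega$ additively. Let $a(t)\in\C^{\cV}$ be the trajectory of $H_2+Z^N$ with $a(0)=\eps A(0)$, and write $a_k(t)=\eps e^{-i\tilde\omega_kt}A^N_k(\nu t)$. These rotations leave $Z^N$ unchanged. By Lemma \ref{lem:lattice}, $A^N$ solves a polynomial system whose coefficients converge to those of \eqref{model}. Hence $A^N\to A$ uniformly on $[0,T_0]$.

Let $v=\Phi(a)$. The components of $\partial_tv-J\nabla H(v)$ in $\cS$ are $O(\eps^{M+1})$. The part of $\nabla H(\Phi(a))$ outside $\cS$ is analytic in $a\in\C^{\cV}$ for the norm $|\cdot|_{3/4}$, with uniform bounds by \eqref{B2}. Its Taylor terms of degree at most $M$ vanish, by the definition of $\cS$. So this part is also $O(\eps^{M+1})$, and Proposition \ref{prop:stab} concludes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}
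Propositions \ref{prop:2} and \ref{prop:1} give model solutions with
\begin{equation}\label{ratio}
\cN_s(A(T_0))^2\ge c_s\,n^{\frac{4s-2}3}\,\cN_s(A(0))^2,
\end{equation}
for $s>\frac12$ if $d=2$ and for $s>1$ if $d=1$. We first fix $n$ large, then apply Proposition \ref{prop:real} and let $N\to\infty$. In the original variables the solution is defined up to the time $T=T_0N^{-3/2}\nu^{-1}$, which tends to $0$ by \eqref{eps}. Its slope is $O(\eps)$. Note that the condition $m\beta<\frac32$ means $\beta<s_d-\frac12$.

For Theorem \ref{thm1}, take $\beta=s-\frac12$ and $\eps_0=c\,\delta/\cN_s(A(0))$, with $c$ small depending on $s$ and $g$. By \eqref{norms} and \eqref{ratio}, for large $N$,
\[
\norm{U(0)}_{\cH^s}\le\delta,\qquad\norm{U(T)}_{\cH^s}\ge c'\delta\,n^{\frac{2s-1}3},
\]
with $c'$ independent of $n$. The last quantity exceeds $\delta^{-1}$ if $n$ is large.

For Theorem \ref{thm2}, use \eqref{ratio} with $s=\sigma$, and take $r-\frac12<\beta<s_d-\frac12$. The H\"older norms are $O(N^{r-\frac12}\eps)$, which tends to $0$. The upper bound on $\norm{U(0)}_{\cH^\sigma}$ holds for every $\sigma$ because $u(0)$ has bounded spectrum. The lower bound at time $T$ uses only the modes $k^N$.

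For Theorem \ref{thm3}, take the solution of Proposition \ref{prop:2}, with $\beta=1$ and $N_0=3R_0N$. By \eqref{norms}, the initial energy is comparable to $n\eps^2$, and only $o(\eps^2)$ of it lies above $N_0$. At time $T$ the frequencies above $\frac\theta2n^{2/3}N$ carry an energy at least $c\,\theta^{5/2}n\eps^2$. The constants do not depend on $n$, and it remains to choose $n$ with $\theta n^{2/3}\ge6R_0\Lambda$.\qed

\section{Energy estimates on a long torus}\label{sec:energy}

In this section we prove Proposition \ref{prop:stab}. Constants are independent of $N$ unless we say otherwise. We write $\norm\cdot_X=\norm\cdot_{3/4}$ and $\norm\cdot_Y=\norm\cdot_{9/4}$, and $\av{\cdot,\cdot}$ for the averaged scalar product.

\subsection{Multilinear bounds}

\begin{lemma}\label{lem:kernel}
If $|u|_{3/4}$ is small, then $H=H_2+\sum_{n\ge3}H_n$, where
\[
H_n(u)=\sum_{\xi_1+\dots+\xi_n=0}h_n(\xi_1,\dots,\xi_n)[\hat u(\xi_1),\dots,\hat u(\xi_n)],\qquad|h_n|\le C^n\prod_i|\xi_i|^{\frac34},
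\]
and $h_n$ is symmetric. If $d=1$, then also $|h_3|\le C\xi_{\min}^{5/4}\,\xi_{\max}$, where $\xi_{\min}$ and $\xi_{\max}$ are the smallest and the largest of the $|\xi_i|$.
\end{lemma}

\begin{proof}
We drop the tildes. The area is a power series in $\nabla\eta$, and $|\widehat{\nabla\eta}|\le C|\xi|^{3/4}|\hat u|$. After a vertical shift by $\eta$, the kinetic energy is the minimum of $\frac12\int_{-\infty}^0\av{\nabla_{x,y}\phi\cdot(\mathrm{Id}+\mathsf E)\nabla_{x,y}\phi}\,dy$ over the functions $\phi$ with trace $\psi$, where
\[
\mathsf E=\begin{pmatrix}0&-\nabla\eta\\-\nabla\eta^\top&|\nabla\eta|^2\end{pmatrix}.
\]
Let $\mathsf P$ be the orthogonal projection onto the closure of the gradients of functions with zero trace, and let $\mathsf F=\nabla_{x,y}e^{y|D|}\psi$. The gradient of the minimizer is $\sum_j(-\mathsf{PE})^j\mathsf F$, and the minimum is
\[
\tfrac12\sum_{j\ge0}\big((\mathrm{Id}+\mathsf E)(-\mathsf{PE})^j\mathsf F,\mathsf F\big)_{L^2}.
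\]
The projection $\mathsf P$ commutes with horizontal translations, so it acts on each Fourier mode as a contraction of $L^2(dy)$. Also $\norm{\hat{\mathsf F}(\xi)}_{L^2(dy)}=|\xi|^{1/2}|\hat\psi(\xi)|\le C|\xi|^{3/4}|\hat u(\xi)|$. At most $C^n$ terms have degree $n$, which gives the first bound.

For $d=1$, formula \eqref{H34} reads $H_3=-\frac12\sum(\xi_2\xi_3+|\xi_2\xi_3|)\hat\eta(\xi_1)\hat\psi(\xi_2)\hat\psi(\xi_3)$. The coefficient vanishes unless $|\xi_1|=|\xi_2|+|\xi_3|$. In terms of $u$ it then has size $|\xi_1|^{-1/4}|\xi_2\xi_3|^{5/4}$.
\end{proof}

Write $\nabla H(u)=\omega u+\sum_{n\ge2}\cB_n(u,\dots,u)$, with $\cB_n$ symmetric. Young's inequality gives, for $\sigma\ge0$,
\begin{align}
\norm{\cB_n(f_1,\dots,f_n)}_{-\frac34}&\le C^n\norm{f_1}_X\prod_{l\ge2}|f_l|_{\frac34},\label{B1}\\
|\cB_n(f_1,\dots,f_n)|_\sigma&\le C_\sigma C^n\sum_i|f_i|_{\sigma+\frac32}\prod_{l\ne i}|f_l|_{\frac34}.\label{B2}
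\end{align}
Estimate \eqref{B2} also holds with $\norm\cdot_\sigma$ on the left, when in each term one factor of our choice is measured in the $\norm\cdot$ norm of the same index. If $d=1$ and $f$ has spectrum in $|\xi|\le C_0$, then for $\sigma\in\R$
\begin{equation}\label{B3}
\norm{\cB_2(f,f')}_\sigma\le C|f|_0\norm{f'}_{\sigma+1}.
\end{equation}
Let $\cL(u)=D\nabla H(u)$, which is a symmetric operator. If $|u|_{9/4}\le C\eps$, then $\norm{(\cL(u)-\omega)f}_X\le C\eps\norm f_Y$. For large $N$ it follows that
\begin{equation}\label{ell}
\norm f_Y\le C\big(\norm{\cL(u)f}_X+\norm f_X\big).
\end{equation}

We shall construct $u$ by Galerkin approximation. From now on $H$ is restricted to the frequencies $|\xi|\le K$, where $K\ge C_0$. The bounds above and the hypotheses on $v$ remain true, and no constant will depend on $K$. Let $u$ solve the resulting ordinary differential equation \eqref{eq:u} with $u(0)=v(0)$, and put $w=u-v$. We work on an interval $[0,T']\subset[0,T_0/\nu]$ on which
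\begin{equation}\label{boot}
|w|_{\frac94}\le\eps^2 .
\end{equation}
By \eqref{B2}, on this interval
\begin{equation}\label{boot2}
|u|_{\frac94}+|\partial_tu|_{\frac34}\le C\eps,\qquad|\partial_tw|_{\frac34}+|\partial_tv-J\omega v|_0\le C\eps^2 .
\end{equation}

\subsection{The linearized equation}

\begin{lemma}\label{lem:lin}
Let $\cL$ be either $\cL(u)$ or $\int_0^1\cL(v+\theta w)\,d\theta$. If $\partial_th=J\cL h+f$ on $[0,T']$ and $N$ is large, then
\[
\norm{h(t)}_X\le C\Big(\norm{h(0)}_X+\int_0^t\norm f_X\Big).
\]
\end{lemma}

\begin{proof}
Write $\cL=\omega+2\cB_2(v,\cdot)+\cL_2$. By \eqref{B1} and \eqref{boot2},
\[
\norm{\cL_2h}_{-\frac34}+\norm{(\partial_t\cL_2)h}_{-\frac34}\le C\eps^2\norm h_X .
\]
The energy $\mathcal E=\av{\cL h,h}+\norm h_0^2$ is comparable to $\norm h_X^2$. Since $\av{\cL h,J\cL h}=\av{h,J\omega h}=0$,
\[
\dot{\mathcal E}=Q(v,h,h)+O\big(\eps^2\mathcal E+\norm h_X\norm f_X\big),
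\]
where
\[
Q(v,h,h)=2\av{\cB_2(J\omega v,h),h}+4\av{J\cB_2(v,h),h}.
\]
For $d=2$ we have $Q=O(\eps\mathcal E)=O(\nu\mathcal E)$, and the Gronwall lemma applies.

Let $d=1$, so that $\nu=\eps^2$. We regard $Q$ as a trilinear form, symmetric in its last two arguments, whose first frequency lies in $C_0^{-1}\le|\xi_1|\le C_0$. Then $1+|\xi_2|\approx1+|\xi_3|\approx\xi_{\max}$, and the kernel of $Q$ is $O(\xi_{\min}^{5/4}\xi_{\max})$ with $\xi_{\min}\le C_0$.

Where $\xi_{\max}>\eps^{-2}$ the kernel is $O(\eps\,\xi_{\max}^{3/2})$, so this region contributes $O(\eps^2\mathcal E)$. Let $Q^\flat$ be the rest of $Q$. We remove it by a correction of the energy. We claim that for all signs
\begin{equation}\label{div}
|\omega(\xi_1)\pm\omega(\xi_2)\pm\omega(\xi_3)|\ge c\,\xi_{\min}\,\xi_{\max}^{1/2}.
\end{equation}
Indeed, let the moduli be $a\le a'\le a+a'$, so that $a\ge1/N$ and $a+a'\ge1/C_0$. Write $\omega(r)=r\varphi(r)$ with $\varphi(r)^2=r+g_N/r$. For large $N$,
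\[
\varphi(a+a')^2-\varphi(a)^2=a'\Big(1-\frac{g_N}{a(a+a')}\Big)\ge\frac{a'}2,
\]
and likewise $\varphi(a+a')\ge\varphi(a')$. Hence
\[
\omega(a+a')-\omega(a)-\omega(a')\ge a\big(\varphi(a+a')-\varphi(a)\big)\ge c\,a\sqrt{a'} .
\]
The other combinations of signs are larger in modulus. This proves \eqref{div}.

We diagonalize $J$ and divide the kernel of $Q^\flat$ by these quantities. This gives a real trilinear form $\mathcal C$, with kernel $O(\xi_{\max}^{1/2})$, such that
\[
\mathcal C(J\omega v,h,h)+2\,\mathcal C(v,h,J\omega h)=Q^\flat(v,h,h).
\]
Since $\xi_{\max}\le\eps^{-2}$ on its support,
\[
|\mathcal C(v,h,h')|\le C|v|_0\norm h_X\min\big(\norm{h'}_{-\frac14},\ \eps^{-1}\norm{h'}_{-\frac34}\big).
\]
In particular $\mathcal E-\mathcal C(v,h,h)\approx\norm h_X^2$. Moreover
\[
\tfrac d{dt}\,\mathcal C(v,h,h)-Q^\flat(v,h,h)=\mathcal C(\partial_tv-J\omega v,h,h)+2\,\mathcal C\big(v,h,2J\cB_2(v,h)+J\cL_2h+f\big).
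\]
We bound the first term by \eqref{boot2}. For $\cB_2(v,h)$ we use \eqref{B3} with $\sigma=-\frac14$, and for $\cL_2h$ we use the second entry of the minimum. The right side is then $O(\eps^2\mathcal E+\norm h_X\norm f_X)$. The Gronwall lemma applied to $\mathcal E-\mathcal C(v,h,h)$ concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}
\subsubsection{The difference}
The function $w$ solves the equation of Lemma \ref{lem:lin} for the averaged operator, with $w(0)=0$ and $\norm f_X\le C\eps^M$. Hence
\begin{equation}\label{low}
\norm w_X\le C\eps^{M-2}.
\end{equation}

\subsubsection{Two time derivatives}
The function $h=\partial_t^2u=J\cL(u)\partial_tu$ solves
\[
\partial_th=J\cL(u)h+f,\qquad f=JD^2\nabla H(u)[\partial_tu,\partial_tu].
\]
By \eqref{ell}, $\norm{\partial_tu}_Y\le C(\norm h_X+\eps)$. By \eqref{B2} and \eqref{boot2}, the contribution of $\cB_n$ to $\norm f_X$ is at most $C^n\eps^{n-1}\norm{\partial_tu}_Y$.

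When $d=1$ we need a better bound for $n=2$. We write
\[
\cB_2(\partial_tu,\partial_tu)=\cB_2(\partial_tv,\partial_tv+2\partial_tw)+\cB_2(\partial_tw,\partial_tw).
\]
By \eqref{B3} and \eqref{B2}, its norm in $X$ is at most $C\eps^2+C\eps\norm{\partial_tw}_{7/4}+C\eps^2\norm{\partial_tw}_Y$. Also
\[
\norm{\partial_tw}_{\frac74}\le\eps\norm{\partial_tw}_Y+\eps^{-2}\norm{\partial_tw}_X\le\eps\norm{\partial_tw}_Y+C .
\]
In both dimensions we obtain $\norm f_X\le C\nu\norm h_X+C\eps$.

As $\norm{h(0)}_X\le C\eps$, Lemma \ref{lem:lin} and the Gronwall lemma give $\norm h_X+\norm{\partial_tu}_Y\le C\eps^{-1}$. By \eqref{eq:u} and \eqref{B2}, $\norm{\omega u}_Y\le\norm{\partial_tu}_Y+C\eps\norm u_{15/4}$. Therefore
\begin{equation}\label{high}
\norm w_{\frac{15}4}\le C\eps^{-1}.
\end{equation}

\subsubsection{Closing the bootstrap}
The Cauchy-Schwarz inequality on $\Gamma_N$, followed by interpolation between \eqref{low} and \eqref{high}, gives
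\[
|w|_{\frac94}\le CN^{\frac d2}\norm w_{\frac72}\le CN^{\frac d2}\eps^{\frac{M-2}{12}-1}.
\]
Choose $M$ with $\frac{M-2}{12}>3+\frac d{2\beta}$. Then the right side is $o(\eps^2)$. By continuity, for large $N$ the Galerkin solution exists and satisfies \eqref{boot} on all of $[0,T_0/\nu]$.

\subsubsection{Smoothness}
Now fix $N$, and allow constants to depend on it. Then $|f|_{3/4}\le C\norm f_Y$, so all derivatives of $\nabla H$ at $u$ are bounded multilinear maps from $Y$ to $X$.

Let $k\ge3$. Suppose that $\partial_t^ju$ is bounded in $Y$ for $j\le k-2$, and that $\partial_t^{k-1}u$ is bounded in $X$. We have proved this for $k=3$. Differentiating \eqref{eq:u} $k-1$ times and using \eqref{ell}, we get $\norm{\partial_t^{k-1}u}_Y\le C(1+\norm{\partial_t^ku}_X)$. After one more differentiation, $\partial_t^ku$ solves the equation of Lemma \ref{lem:lin} with a source that is at most linear in $\partial_t^{k-1}u$. Its initial value is bounded by \eqref{B2}, since $u(0)$ is a trigonometric polynomial. So $\partial_t^ku$ is bounded in $X$, and the induction continues.

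Next apply $\partial_t^k\partial_x^\alpha$ to \eqref{eq:u} and use \eqref{ell}. An induction on $|\alpha|$, and for fixed $|\alpha|$ on $k$, bounds every $\partial_t^k\partial_x^\alpha u$ in $Y$. All these bounds are uniform in $K$. Letting $K\to\infty$ along a subsequence, we obtain a smooth solution of the full system that satisfies \eqref{boot}.\qed

\appendix

\section{The interaction coefficients}\label{app:coef}

We prove Lemma \ref{lem:coef}. Such coefficients are classical. See \cite{McG} for triads, \cite{Cra} for the self-interaction and \cite{HGS} for the interaction of two wave trains. We include the computation because the signs matter.

By (G1), a relation $\pm k_1\pm\dots\pm k_l=0$ in $\cV$ holds only if it holds formally in the generators. Counting the first frequency of each chain, and then the pumps, one sees that for $l\le m+2$ such a relation either is a step or cancels in pairs. This gives the form of $Z$.

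\subsection{The case \texorpdfstring{$d=2$}{d=2}}
Let $k_0=k_1+k_2$ be a step and $r_i=|k_i|$. Take $\eta=\sum a_i\cos\theta_i$ and $\psi=\sum a_ir_i^{1/2}\sin\theta_i$, where $a_i=\sqrt2\,r_i^{-1/4}|A_{k_i}|$. Then $H_3=\frac14S\,a_0a_1a_2\cos(\theta_0-\theta_1-\theta_2)$, with
\[
S=\sqrt{r_1r_2}\,(k_1\cdot k_2+r_1r_2)+\sum_{i=1,2}\sqrt{r_0r_i}\,(k_0\cdot k_i-r_0r_i).
\]
Thus $\kappa=2^{-3/2}(r_0r_1r_2)^{-1/4}S$. For $r_1=R$ and $r_2=1$, the law of cosines gives
\[
2S=\sqrt R\,\big(r_0^2-(R-1)^2\big)+\sqrt{r_0}\,\big((r_0-1)^2-R^2\big)+\sqrt{r_0R}\,\big((r_0-R)^2-1\big).
\]
Here $r_0=R(1+R^{-3/2})^{2/3}=R+\frac23R^{-1/2}+O(R^{-2})$. The first two terms add up to $\frac83R+O(1)$, and the third is $-R+O(1)$. So $S/R$ is an analytic function of $R^{-1/2}$, equal to $\frac56$ at the origin. This proves part (1).

\subsection{The case \texorpdfstring{$d=1$}{d=1}}
We describe each wave by its signed phase speed $c_i$ and its positive wave number $k_i=c_i^2$:
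\[
\eta=\sum a_i\cos\theta_i,\qquad\psi=\sum a_ic_i\sin\theta_i,\qquad\theta_i=c_i^2x-c_i^3t+\text{const}.
\]
Its slope is $s_i=a_ik_i$, and its energy is $E_i=\frac12s_i^2$. From \eqref{H34},
\[
\partial_\eta H_3=\tfrac12\sum_{i,j}s_is_jc_ic_j\cos(\theta_i+\theta_j),\qquad
\partial_\psi H_3=\sum_{k_i>k_j}a_is_jc_j(k_i-k_j)\sin(\theta_i-\theta_j).
\]
Let $\Theta=Kx-\varpi t+\text{const}$, with $K>0$, and put $\mathsf D=\varpi^2-K^3$. Solving \eqref{bound}, one finds that a term $Q\cos\Theta$ in $\partial_\eta H_3$ and a term $P\sin\Theta$ in $\partial_\psi H_3$ contribute to $\frac12DH_3(U_1)U_2$, respectively,
\begin{equation}\label{resp}
\frac{KQ^2}{4\mathsf D}\qquad\text{and}\qquad\frac{K^2P^2}{4\mathsf D}.
\end{equation}
There are no mixed terms, because no sum $k_i+k_j$ equals a difference. For $\Theta=\theta_i\pm\theta_j$ the denominators are
\[
\mathsf D_+=-c_i^2c_j^2(3c_i^2-2c_ic_j+3c_j^2),\qquad\mathsf D_-=(c_i-c_j)^2c_j^2(3c_i^2+4c_ic_j+2c_j^2).
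\]

\subsubsection*{One wave}
The surface part of $H_4$, its kinetic part and the second harmonic contribute $-\frac3{64}s_i^4$, $\frac1{16}s_i^4$ and $-\frac1{32}s_i^4$. The total is $-\frac1{16}E_i^2$.

\subsubsection*{Two waves}
Let $k_j<k_i$ and $x=c_j/c_i$. The surface part of $H_4$ gives $-\frac3{16}s_i^2s_j^2$. The kinetic part gives
\[
\frac{a_i^2a_j^2}{16}\Big((k_i+k_j)(c_i^3+c_j^3)^2+(k_i-k_j)(c_i^3-c_j^3)^2-2c_i^8-2c_j^8\Big)=\frac{s_i^2s_j^2}8(2x+x^2-x^4).
\]
Adding the two terms \eqref{resp}, we obtain $\cT(x)E_iE_j$, where
\[
\cT(x)=-\frac34+x+\frac{x^2-x^4}2-\frac{1+x^2}{3-2x+3x^2}+\frac{(1-x)^2(1+x)^4}{3+4x+2x^2}.
\]
Up to $O(x^3)$, the last two fractions equal $\frac13+\frac29x+\frac4{27}x^2$ and $\frac13+\frac29x-\frac{23}{27}x^2$. This gives \eqref{Texp}.

\subsubsection*{A step}
Label $\xi',\xi,p,q$ by $0,1,2,3$, so that $c_3<0$. The phase $\vartheta=\theta_0+\theta_3-\theta_1-\theta_2$ is constant. We compute the coefficient of $s_0s_1s_2s_3\cos\vartheta$, which is homogeneous of degree $0$, in the limit of thin steps. Take $c_0=1$ and $c_2\to0$. By \eqref{smallr}, $c_1\to1$, $c_3/c_2\to-1$ and $k_0-k_1=k_2-k_3=O(c_2^3)$.

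The surface part of $H_4$ contributes $-\frac38$.

For frequencies $\xi,\xi^*$ in $\psi$ and $\zeta,\zeta^*$ in $\eta$, the kinetic part has the kernel
\[
\tfrac14|\xi||\xi^*|\big(|\xi+\zeta|+|\xi+\zeta^*|-|\xi|-|\xi^*|\big).
\]
The bracket vanishes if $\xi$ and $\xi^*$ are the two large frequencies. It is $O(c_2^2)$ if exactly one of them is large, and the contribution is then $O(c_2)$. If both are small the contribution is $O(c_2^2)$.

There remain three cross terms in \eqref{resp}.
\begin{itemize}
\item The phases $\theta_0+\theta_3$ and $\theta_1+\theta_2$ give $Kc_0c_1c_2c_3/(2\mathsf D_+)$, which tends to $\frac16$.
\item The phases $\theta_0-\theta_2$ and $\theta_1-\theta_3$ give $K^4c_2c_3/(2k_0k_1\mathsf D_-)$, which tends to $-\frac16$.
\item For $\theta_0-\theta_1$ and $\theta_2-\theta_3$ one has $K=O(c_2^3)$ and $\mathsf D_-\approx K^2$. The contribution $K^4c_1c_3/(2k_0k_2\mathsf D_-)$ tends to $0$.
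\end{itemize}
The total tends to $-\frac38$. Since $s_i=(2E_i)^{1/2}$, this proves that $\kappa>0$ on thin steps.\qed

\section{The choice of frequencies}\label{app:freq}

\subsection{Proof of Lemma \ref{lem:generic}}
After the extension by a step from $\xi$ to $\xi'$, an integer combination of the $\hat v$ has the form
\[
(X,Y)=(X_0,Y_0)+l\hat p+l'\hat q .
\]
Here $(X_0,Y_0)$ comes from the old configuration, and $l'=0$ if $d=2$. We may assume $(l,l')\ne0$. There are countably many such combinations, and each is analytic in $r$. By \eqref{smallr}, $X$ is not identically zero. This gives (G1) outside a countable set.

For (G2) it suffices to prove the following: if $Y^4=|X|^6$ for all $r$, then $\pm(X,Y)$ is identically one of $\hat p,\hat q,\hat\xi'$. Letting $r\to0$, we get $Y_0^4=|X_0|^6$.

Suppose first that $X_0\ne0$. After a change of sign, $Y=\Omega(X)$ for small $r$. We expand this identity using \eqref{smallr}.
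\begin{itemize}
\item For $d=1$, the terms of order $r$ give $l=l'$. Thus $(X,Y)=(X_0,Y_0)+l(\hat\xi'-\hat\xi)$. Differentiating with respect to $\xi'$, which is not constant, we find $\Omega'(X)=\Omega'(\xi')$. So $X=\xi'$.
\item For $d=2$, the terms of order $r$ and $r^{3/2}$ give $\nabla\Omega(X_0)=\nabla\Omega(\xi)$, that is $X_0=\xi$. The function $t\mapsto\Omega(\xi+tp)-\Omega(\xi)-t\,\Omega(p)$ is strictly convex and vanishes at $0$, $1$ and $l$. So $l=1$.
\end{itemize}

Suppose now that $X_0=0$, so that $Y_0=0$. For $d=2$ we get $|l|=1$. For $d=1$ the ratio $q/p$ is not constant, by \eqref{smallr}. By homogeneity, $Y=\pm\Omega(X)\ne0$ on an open set of pairs $(p,q)$. Differentiating in $p$, we get $\pm X=p$ if $l\ne0$. Differentiating in $q$, we get $\pm X=q$ if $l'\ne0$.

Finally, for a new chain $(X,Y)=(X_0,Y_0)+l\hat\zeta$ with $l\ne0$. If $Y=\pm\Omega(X)$ on an interval, then differentiating in $\zeta$ gives $\pm X=\zeta$.\qed

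\subsection{Proof of Lemma \ref{lem:lattice}}
We use the classical rounding argument of Bambah and Chowla \cite{BC} for sums of two squares.

Approximate the first frequency of each chain by a nearest lattice point, and proceed one step at a time. Suppose that $\xi^N\to\xi$ has been chosen. Let $P\in\R^2$ denote $(p,q)$ if $d=1$ and $p$ if $d=2$, and let $P_0$ be its value for the step under consideration. Put
\[
F_N(P)=\omega\Big(\xi^N+\sum_{\mathrm{pumps}}p\Big)-\omega(\xi^N)-\sum_{\mathrm{pumps}}\omega(p)-\nu\Delta .
\]
Near $P_0$, the function $F_N$ converges in $C^3$ to a function $F$ with $F(P_0)=0$. We have $\nabla F(P_0)\ne0$ because $\nabla\Omega$ is injective. The eigenvalues of $D^2\Omega(k)$ are $\frac34|k|^{-1/2}$ and, if $d=2$, also $\frac32|k|^{-1/2}$. Since the step is thin, $D^2F(P_0)$ is negative definite. So the curve $\{F=0\}$ has nonzero curvature, and its points with a rational tangent direction accumulate at $P_0$.

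Fix such a point $P_1$. Choose a basis of $\Z^2$ whose first vector is tangent at $P_1$. In the corresponding coordinates, $\{F_N=0\}$ is a graph $x_2=\phi_N(x_1)$ near $P_1$. After a change of sign, $\phi_N''\approx1$, and $\phi_N$ has a minimum at a point of the graph that tends to $P_1$.

Take $x_2\in N^{-1}\Z$ with $0\le x_2-\min\phi_N<1/N$. A solution $x_1$ of $\phi_N(x_1)=x_2$ lies within $O(N^{-1/2})$ of the minimum, so $\phi_N'(x_1)=O(N^{-1/2})$. Rounding $x_1$ to $N^{-1}\Z$ gives a lattice point $P^N\to P_1$ with
\[
F_N(P^N)=O(N^{-\frac32})=o(\nu),
\]
by \eqref{eps}. A diagonal argument as $P_1\to P_0$ concludes the proof.\qed

\begin{thebibliography}{99}

\bibitem{Ai} A. Ai: \textit{Improved low regularity theory for gravity-capillary waves}, preprint, 2023.

\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily: \textit{On the water-wave equations with surface tension}, Duke Math. J. 158 (2011).

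\bibitem{BC} R. P. Bambah, S. Chowla: \textit{On numbers which can be expressed as a sum of two squares}, Proc. Nat. Inst. Sci. India 13 (1947).

\bibitem{BD} M. Berti, J.-M. Delort: \textit{Almost global solutions of capillary-gravity water waves equations on the circle}, Springer, 2018.

\bibitem{BFF} M. Berti, R. Feola, L. Franzoi: \textit{Quadratic life span of periodic gravity-capillary water waves}, Water Waves 3 (2021).

\bibitem{BMM} M. Berti, A. Maspero, F. Murgante: \textit{Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence}, arXiv:2212.12255.

\bibitem{CDS} R. Carles, E. Dumas, C. Sparber: \textit{Geometric optics and instability for NLS and Davey-Stewartson models}, J. Eur. Math. Soc. 14 (2012).

\bibitem{CMSW} R. M. Chen, J. L. Marzuola, D. Spirn, J. D. Wright: \textit{On the regularity of the flow map for the gravity-capillary equations}, J. Funct. Anal. 264 (2013).

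\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao: \textit{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

\bibitem{CNP} C. Connaughton, S. Nazarenko, A. Pushkarev: \textit{Discreteness and quasiresonances in weak turbulence of capillary waves}, Phys. Rev. E 63 (2001).

\bibitem{CS} W. Craig, C. Sulem: \textit{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).

\bibitem{Cra} G. D. Crapper: \textit{An exact solution for progressive capillary waves of arbitrary amplitude}, J. Fluid Mech. 2 (1957).

\bibitem{FF} J. Fajans, L. Friedland: \textit{Autoresonant (nonstationary) excitation of pendulums, Plutinos, plasmas, and other nonlinear oscillators}, Amer. J. Phys. 69 (2001).

\bibitem{FMM} R. Feola, R. Montalto, F. Murgante: \textit{Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves}, arXiv:2604.20968.

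\bibitem{HGS} S. J. Hogan, I. Gruman, M. Stiassnie: \textit{On the changes in phase speed of one train of water waves in the presence of another}, J. Fluid Mech. 192 (1988).

\bibitem{HITW} J. K. Hunter, M. Ifrim, D. Tataru, T. K. Wong: \textit{Long time solutions for a Burgers-Hilbert equation via a modified energy method}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{IT} M. Ifrim, D. Tataru: \textit{The lifespan of small data solutions in two dimensional capillary water waves}, Arch. Ration. Mech. Anal. 225 (2017).

\bibitem{IP} A. D. Ionescu, F. Pusateri: \textit{Long-time existence for multi-dimensional periodic water waves}, Geom. Funct. Anal. 29 (2019).

\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante, S. Terracina: \textit{Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.

\bibitem{McG} L. F. McGoldrick: \textit{Resonant interactions among capillary-gravity waves}, J. Fluid Mech. 21 (1965).

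\bibitem{Ng} H. Q. Nguyen: \textit{A sharp Cauchy theory for the 2D gravity-capillary waves}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\bibitem{PN1} T. de Poyferr\'e, Q.-H. Nguyen: \textit{A paradifferential reduction for the gravity-capillary waves system at low regularity and applications}, Bull. Soc. Math. France 145 (2017).

\bibitem{PN2} T. de Poyferr\'e, Q.-H. Nguyen: \textit{Strichartz estimates and local existence for the gravity-capillary waves with non-Lipschitz initial velocity}, J. Differential Equations 261 (2016).

\bibitem{Said1} A. R. Said: \textit{A geometric proof of the quasi-linearity of the water-waves system}, SIAM J. Math. Anal. 55 (2023).

\bibitem{Said2} A. R. Said: \textit{Regularity results on the flow maps of periodic dispersive Burgers type equations and the Gravity-Capillary equations}, arXiv preprint, 2021.

\bibitem{Tu} Y. Tu: \textit{Small scale creation in 2D gravity-capillary water waves with vorticity}, arXiv:2604.19380.

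\bibitem{Zak} V. E. Zakharov: \textit{Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968).

\bibitem{ZF} V. E. Zakharov, N. N. Filonenko: \textit{Weak turbulence of capillary waves}, J. Appl. Mech. Tech. Phys. 8 (1967).

\end{thebibliography}
\end{document}
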